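# How many invariant tori survive a resonance? A counterexample, and the case of finite multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing conjecture of KAM theory asserts that a resonant torus of multiplicity $m$ of a convex integrable Hamiltonian leaves at least $m+1$ lower-dimensional invariant tori under any sufficiently small analytic perturbation. We disprove it for every $m\ge5$. We construct analytic perturbations of $\frac12|I|^2$, tending to zero on a fixed complex domain, under which exactly $m$ tori survive for almost every frequency. In the other direction, for a fixed family $h+\varepsilon f$ we prove the bound $m+1$ for most frequencies, provided that the critical points of the averaged perturbation have finite multiplicity.

## 1. Introduction

### The problem

Let $n=d+m$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Consider a real analytic Hamiltonian
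$$H=h(I)+f(\theta,q,I),\qquad (\theta,q)\in\mathbb T^d\times\mathbb T^m,\quad I=(y,p)\in\mathbb R^d\times\mathbb R^m .$$
Suppose that $\nabla h(I(\omega))=(\omega,0)$, with $\omega\in\mathbb R^d$ nonresonant. For $f=0$, the torus $\{I=I(\omega)\}$ is resonant of multiplicity $m$ and is foliated by invariant $d$-tori.

Write $D=\omega\cdot\partial_\varphi$, and let $\langle\cdot\rangle$ be the mean over $\varphi\in\mathbb T^d$. An **$\omega$-torus** of $H$ is a solution of $D\iota=X_H\circ\iota$ of the form
$$\iota(\varphi)=\big(\varphi+u(\varphi),\ \beta+v(\varphi),\ I(\omega)+J(\varphi)\big),\qquad \langle u\rangle=0,\quad\langle v\rangle=0,$$
with $\beta\in\mathbb T^m$ and periodic $u,v,J$. For nonresonant $\omega$, distinct $\omega$-tori have disjoint images. The **$C^r$-size** of $\iota$ is $\|(u,v,J)\|_{C^r}$.

As usual in KAM theory, a torus *survives* if it is only slightly deformed, that is, if its $C^r$-size tends to zero with the perturbation, for each $r$. Some control of derivatives is needed for a count to be meaningful. Already for $\frac12|I|^2+\varepsilon\cos q$ with $d\ge2$ and $m=1$, each libration of frequency $k\cdot\omega$, $k\in\mathbb Z^d$, gives an $\omega$-torus. These secondary tori accumulate in $C^0$ on the elliptic one.

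The conjecture says that **at least $m+1$ tori survive**, this being the minimal number of critical points of a function on $\mathbb T^m$. It has two forms.

* **Uniform form.** This holds for every sufficiently small perturbation. Kappeler and Pöschel [KP] state the conjecture as the extension of the Bernstein–Katok theorem, which is uniform in this sense. One may weaken it by asking for the conclusion only for most $\omega$.
* **One-parameter form.** This holds for $h+\varepsilon f$ and most $\omega$, when $f$ is fixed and $\varepsilon\to0$. See Corsi and Gentile [CG].

### Previous results

For convex $h$ and $d=1$, Bernstein and Katok [BK] proved the conjecture. For convex $h$ and $m=1$, Cheng obtained one torus for every Diophantine $\omega$ [C1] and two for most $\omega$ [C2].

For $d,m\ge2$, the known multiplicity results require nondegenerate critical points of the averaged perturbation. See Treshchev [Tre], Cheng–Wang [CW], Cong–Küpper–Li–You [CKLY] and Li–Yi [LY]. Qian, Li and Yang [QLY] allow the nondegeneracy to appear at a higher order in $\varepsilon$, and obtain $2^m$ tori.

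Without a nondegeneracy assumption, one torus is known to survive in time-reversible forced systems [CG], and for a class of nonconvex $h$ (Trujillo [Tru], extending Plotnikov–Kuznetsov [PK]).

### New results

**Theorem A.** *Let $d\ge2$, $m\ge5$ and $h=\frac12|I|^2$. There are $\rho>0$, $r\in\mathbb N$ and real analytic functions $f_j$ with the following properties.*

1. *The $f_j$ are holomorphic on $\{|\operatorname{Im}(\theta,q)|\le\rho\}\times\mathbb C^n$ and tend to $0$ uniformly on its compact subsets.*
2. *For almost every $\omega\in\mathbb R^d$, every $M>0$ and all $j\ge j_0(\omega,M)$, the Hamiltonian $h+f_j$ has exactly $m$ $\omega$-tori of $C^r$-size at most $M$.*

So the uniform form is false. It remains false if one asks only for most frequencies, and only for tori that are bounded in $C^r$.

Put $\bar f_\omega(q)=\langle f(\cdot,q,I(\omega))\rangle$. The *multiplicity* of a critical point of $\bar f_\omega$ is the dimension of the ring of germs modulo the partial derivatives of $\bar f_\omega$. Nondegenerate critical points are those of multiplicity one.

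**Theorem B.** *Let $\Omega\subset\mathbb R^d$ be bounded and open. Let $I:\Omega\to\mathbb R^n$ be analytic, and let $h,f$ be analytic near $\mathbb T^n\times I(\Omega)$, with $\nabla h(I(\omega))=(\omega,0)$ and $\det h''(I(\omega))\neq0$. Assume that for almost every $\omega$ all critical points of $\bar f_\omega$ have finite multiplicity.*

*Then for every $\alpha>0$ there are $\varepsilon_0,\rho,C>0$ with the following property. If $0<|\varepsilon|<\varepsilon_0$, then for all $\omega\in\Omega$ outside a set of measure less than $\alpha$, the Hamiltonian $h+\varepsilon f$ has at least $m+1$ $\omega$-tori. For each of them, $(u,v,J)$ is holomorphic and bounded by $C|\varepsilon|$ on $|\operatorname{Im}\varphi|<\rho$.*

This proves the one-parameter form, without convexity, except in the presence of a critical point of infinite multiplicity. That is a degeneracy of infinite codimension.

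The sequence in Theorem A is not of the form $\varepsilon_jf$. We do not decide the one-parameter form for infinite multiplicity, nor the uniform form for $m=2,3,4$.

### Method

The proof of Theorem A resembles an idea of Sevryuk [S] from reversible KAM theory. He promotes a parameter to a phase variable and removes the resulting degeneracy by an artificial restoring force. He then shows that the unwanted term vanishes, by averaging an identity that bounds this term by a small multiple of itself.

In Theorem A the parameter is the frequency $\nu$ of a weakly damped, forced oscillator $\dot z=(i\varepsilon\nu-\kappa)z+\kappa F$. We make $\nu$ a function of a new angle $s$. A tiny restoring force pins $s$ at a value that depends on the actions. The system thus tunes itself to resonance for most $\omega$, and the resonance cannot be avoided by discarding frequencies. We embed the oscillator in a convex Hamiltonian by Mañé's construction [Mañ]. The momenta so introduced are shown to vanish by an averaging argument similar to Sevryuk's.

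In Theorem B the added parameter is the whole Floquet matrix, as in the method of Moser [Mo] and Herman discussed in [S]. We combine this with the averaged action, used also in [PK, CG], and with the preparation theorem.

## 2. Two lemmas on functions

The first lemma is a version of Takens's merging of critical points [Ta] that produces a polynomial germ.

**Lemma 1.** *Let $F$ be smooth on a manifold of dimension $m\ge5$. Suppose that the critical points on the level $\{F=0\}$ are $l\ge1$ nondegenerate points of the same index $j\in[1,m-1]$, and that their complement in this level is connected. Then $F$ can be modified in an arbitrarily small neighbourhood of the level so that these points are replaced by one critical point and no others are created. Near this point the new function is a polynomial in suitable smooth coordinates.*

*Proof.* Fix $a_1<\dots<a_l$ in $(-1,1)$ and a large $T$, and put $P(t)=\prod_i(t-a_i)$. Near the $i$-th critical point choose Morse coordinates in which
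$$F=(t-a_i)u_i+Q(v).$$
Here $Q$ is a fixed nondegenerate diagonal form of index $j-1$ on $\mathbb R^{m-2}$.

By connectedness and general position, short pieces of the $t$-axes can be joined into an embedded arc $\Gamma\subset\{F=0\}$, parametrized by $t\in[-T,T]$. Extend the functions $t,v$ to a neighbourhood of $\Gamma$ so that $v=0$ on $\Gamma$ and $dt,dv,dF$ are independent at the noncritical points of $\Gamma$. The only obstruction is one orientation sign on each connecting arc. It is removed by replacing $v_1$ with $-v_1$ in the next Morse chart.

The function $u=(F-Q(v))/P(t)$ is smooth near $\Gamma$. The functions $(t,u,v)$ are coordinates there, and
$$F=uP(t)+Q(v).$$

Choose a smooth even function $b(u)$ with $ub'\ge0$, equal to $u^2$ near $0$ and to $1$ for $|u|\ge1$. Choose a cutoff $0\le\vartheta(t)\le1$ supported in $(-T,T)$ and equal to $1$ on $[-T/2,T/2]$. Put
$$G(t,u)=u\Big[(1-\vartheta(t))P(t)+\vartheta(t)\prod_i\big(t-a_ib(u)\big)\Big].$$
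We locate its critical points.

* For $|t|\ge T/2$ we have $\partial_uG=t^l+O(|t|^{l-1})\ne0$.
* For $|t|<T/2$ and $u\neq0$, we have $G=u'P(t')$ in the local coordinates $t'=t/b(u)$, $u'=ub(u)^l$. This has no critical points, because $P$ has simple zeros.
* For $|t|<T/2$ and $u=0$, we have $\partial_uG=t^l$.

So the origin is the only critical point of $G$, and $G$ is a polynomial near it.

Finally, take a cutoff $\chi(v)$ with small support, equal to $1$ near $0$. For small $\lambda>0$ set
$$\tilde F=F+\chi(v)\big[\lambda G(t,u/\lambda)-uP(t)\big].$$
The bracket is $O(\lambda)$ and is supported in $\{|u|\le\lambda,\ |t|<T\}$. Near $v=0$ we have $\tilde F=\lambda G(t,u/\lambda)+Q(v)$. Elsewhere $\partial_v\tilde F=\nabla Q+O(\lambda)\ne0$. ∎

We use Cartan's Theorems A and B on real analytic manifolds [Ca]: a coherent sheaf is generated by its global sections and has no higher cohomology. In particular, analytic functions on a closed analytic submanifold of a torus extend analytically to the torus.

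**Lemma 2.** *Let $S$ be the disjoint union of a closed analytic submanifold of a torus and a finite set. Let $F$ be smooth on the torus and analytic near the submanifold. For each $\ell$, the function $F$ is a $C^\infty$-limit of analytic functions having the same $\ell$-jet as $F$ along $S$.*

*Proof.* Let $\mathcal I$ be the ideal sheaf of $S$, which is coherent. By Cartan's Theorem B, the section of $\mathcal O/\mathcal I^{\ell+1}$ defined by $F$ lifts to a global analytic function $F_1$. By Cartan's Theorem A and compactness, $\mathcal I^{\ell+1}$ has finitely many global generators $g_i$. A partition of unity gives $F-F_1=\sum a_ig_i$ with smooth $a_i$. Approximate the $a_i$ by trigonometric polynomials. ∎

We also use the Łojasiewicz inequality [Mal]: near an isolated zero $Z_0$ of a real analytic map $G$, one has $|Z-Z_0|^N\le C|G(Z)|$ for some $N$ and $C$.

## 3. The averaged system

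Everything in this section depends only on $d$ and $m$. Write $q=(x,s)\in\mathbb T^{m-1}\times\mathbb T$ and $p=(p_x,p_s)$.

### An isochronous projective plane

Regard the ball $\mathcal B=\{|x|\le3\}$ as a subset of $\mathbb T^{m-1}$, with $x=(x_1,x_2,x_3)\in\mathbb C\times\mathbb C\times\mathbb R^{m-5}$. The set
$$\Sigma=\{(\zeta t,\zeta^2,0):\ \zeta\in\mathbb C,\ t\in\mathbb R,\ |\zeta|^2+t^2=1\}$$
is an analytically embedded real projective plane through $0$. It has the affine coordinate $z=\zeta/t$. The vector field $X_0=(ix_1,2ix_2,0)$ is tangent to $\Sigma$, where it reads $\dot z=iz$.

Affine vector fields of the plane extend analytically to the projective plane. Hence there are analytic vector fields $V_0,V_1,V_2$ on $\mathbb T^{m-1}$ that are tangent to $\Sigma$ and restrict to
$$\dot z=z,\qquad \dot z=1,\qquad \dot z=i,$$
respectively. By Lemma 2, there is also an analytic vector field $X$ on $\mathbb T^{m-1}$ with the same 2-jet as $X_0$ along $\Sigma$.

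### A potential with one critical circle and $m$ critical points

Let $\Delta\ge0$ be smooth on $\mathcal B$ and equal to $\frac12\operatorname{dist}(x,\Sigma)^2$ near $\Sigma$. Put
$$U_0=\tfrac12|x_3|^2+\mu\Delta,\qquad \Psi_1=\tfrac12|X_0|^2+U_0,\qquad \nu(s)=1+\tfrac15\sin^2s.$$
Fix $\mu>0$ so small that $\Psi_1$ has positive definite Hessian on $\mathcal B$. Then $\Psi_1$ has its minimum $0$ at the origin. Also $\Psi_1\le2$ on $\Sigma$ and $\Psi_1\ge9/2$ on $\partial\mathcal B$.

Therefore $\mathcal T=\{\nu^2\Psi_1\le3\}\subset\mathcal B\times\mathbb T$ is a tubular neighbourhood of the circle $\mathcal C=\{x=0\}$, and its interior contains $\Sigma\times\mathbb T$. The critical set of $\nu^2\Psi_1$ in $\mathcal T$ is $\mathcal C$.

The complement of $\mathcal T$ is connected. By cancellation of extrema and rearrangement [Mi, Theorems 8.1 and 4.8], $\nu^2\Psi_1|_{\mathcal T}$ extends to a smooth function on $\mathbb T^m$ with the following properties outside $\mathcal T$. It is a Morse function greater than $3$, it has no local minimum and one local maximum, and its critical points of index $j$ lie on the level $3+j$. Every index $j=1,\dots,m$ occurs, since $H_j(\mathbb T^m,\mathcal C)\ne0$.

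We check the connectedness hypothesis of Lemma 1. Let $L_j$ be a regular level just below $3+j$. By the gradient flow, the regular part of the level $3+j$ is diffeomorphic both to $L_j$ minus finitely many $(j-1)$-spheres and to $L_{j+1}$ minus finitely many $(m-j-1)$-spheres.

The level $L_1\cong\partial\mathcal T$ is connected. For $j\le m-2$, the first spheres have codimension at least two and the second are nowhere dense, so connectedness follows by induction. For $j=m-1$, the regular part is the sphere $L_m$ minus finitely many points.

Apply Lemma 1 for $j=1,\dots,m-1$. We obtain a smooth function $\Psi_0$, equal to $\nu^2\Psi_1$ on $\mathcal T$, with critical set
$$\mathcal C\cup\{P_1,\dots,P_m\}.\tag{1}$$
For some $N_0$ we have $|q-P_j|^{N_0}\le C|\nabla\Psi_0(q)|$ near each $P_j$.

Apply Lemma 2 along $(\Sigma\times\mathbb T)\cup\{P_1,\dots,P_m\}$ with $\ell=N_0+2$. A sufficiently close analytic approximation $\Psi$ still has the critical set (1). Near $P_j$ this follows from the last inequality. Near $\mathcal C$ it follows from positivity of the Hessian in $x$. Elsewhere it follows from $C^1$-closeness.

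### The Hamiltonian

Put
$$A(q)=(\nu(s)X(x),0),\qquad U=\Psi-\tfrac12|A|^2 .$$
Then $U$ has the same 2-jet as $\nu^2U_0$ along $\Sigma\times\mathbb T$.

Let $G$ be the Hamiltonian vector field of $\frac12|p|^2+p\cdot A-U$ on $\mathbb T^m\times\mathbb R^m$. Its zeros are given by $p=-A(q)$ and $\nabla\Psi(q)=0$. They consist of the circle $\{x=0,\ p=0\}$ and the $m$ points $Z_j=(P_j,-A(P_j))$. Fix $N\ge1$ such that
$$|Z-Z_j|^N\le C|G(Z)|\quad\text{near each }Z_j.\tag{2}$$

By Lemma 2, there is an analytic function $\chi$ on $\mathbb T^m$ with
$$\chi=1+O\big(\operatorname{dist}(x,\Sigma)^2\big),\qquad \chi=O(|q-P_j|^{N+2})\quad(1\le j\le m).$$
Choose $\rho>0$ so that $A,U,\chi,V_0,V_1,V_2$ are holomorphic near $\{|\operatorname{Im}q|\le\rho\}$. Set
$$r'=2mdN+(N+1)(d+1),\qquad r=r'+2d+1 .$$

## 4. Proof of Theorem A

**Proposition.** *Let $M\ge1$, $0<\alpha<1$ and $\Omega=\{|\omega|\le M\}$. There are a real analytic $f$, holomorphic on $\{|\operatorname{Im}(\theta,q)|\le\rho\}\times\mathbb C^n$ and bounded there by $\alpha$ for $|I|\le M$, and a compact set $\Omega_*\subset\Omega$ with $|\Omega\setminus\Omega_*|\le\alpha$, such that the following holds. For each $\omega\in\Omega_*$, the Hamiltonian $\frac12|I|^2+f$ has exactly $m$ $\omega$-tori of $C^r$-size at most $M$, and their sizes are at most $\alpha$.*

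Theorem A follows by taking $M=j$, $\alpha=2^{-j}$ and applying the Borel–Cantelli lemma.

### The perturbation

We take
$$H=\tfrac12|y|^2+\tfrac12|p|^2+\varepsilon\,p\cdot A(q)-\varepsilon^2U(q)+H_1,$$
$$H_1=\kappa\,\chi\;p_x\cdot\big(-V_0+(\operatorname{Re}F)V_1+(\operatorname{Im}F)V_2\big)+\delta\,\chi\cos\big(s-S(y)\big).$$
Here $F=\sum_ka_k(y)e^{ik\cdot\theta}$ is a finite sum, and $a_k$ and $S$ are real polynomials. The functions $\operatorname{Re}F$ and $\operatorname{Im}F$ are extended holomorphically from real arguments.

Let $c=1/(4C_0)$, where $C_0\ge1$ is the constant in (10) below. It depends only on the objects of Section 3. The remaining choices are made in the following order.

**(a) The numbers $\gamma$ and $\varepsilon$.** Consider the conditions
$$|ik\cdot\omega-\varepsilon\lambda|\ge\gamma|k|^{-d}\qquad\text{for all }k\ne0,\ \ \lambda\in\{0\}\cup\bigcup_j\operatorname{spec}G'(Z_j).\tag{3}$$
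They exclude a subset of $\Omega$ of measure at most $C\gamma\sum|k|^{-d-1}$, uniformly in $\varepsilon$. Fix $\gamma$ so that this is less than $\alpha/2$. Then fix $\varepsilon>0$ small in terms of $M,\alpha,\gamma$.

**(b) The set $\Omega_*$.** If $\omega$ satisfies (3), the numbers $k\cdot\omega$ are dense in $\mathbb R$, because $d\ge2$. By inner regularity, there are finitely many disjoint compact sets $\Omega_k\subset\Omega$, indexed by distinct $k\in\mathbb Z^d$, on which (3) holds and
$$\varepsilon<k\cdot\omega<\tfrac65\varepsilon\qquad(\omega\in\Omega_k),$$
and whose union $\Omega_*$ satisfies $|\Omega\setminus\Omega_*|\le\alpha$.

**(c) The forcing.** Approximating bump functions with disjoint supports, choose polynomials $a_k$ such that
$$a_k\ge c/2\ \text{ on }\Omega_k,\qquad |F|\le2c\ \text{ for real }\theta,y\text{ with }|y|\le2M.$$
Then choose $0<\kappa\le\varepsilon^3$ so that the first term of $H_1$ is bounded by $\varepsilon^3$ on the complex domain $\{|\operatorname{Im}(\theta,q)|\le\rho,\ |I|\le3M\}$.

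**(d) The tuning.** The map $\nu:[0,\pi/2]\to[1,6/5]$ is a homeomorphism. By the Weierstrass theorem there is a polynomial $S$ with
$$|\varepsilon\nu(S(\omega))-k\cdot\omega|\le\kappa\qquad(\omega\in\Omega_k).\tag{4}$$
Finally choose $0<\delta\le\varepsilon^3$ small in terms of all previous choices. In particular, the second term of $H_1$ is to be bounded by $\varepsilon^3$ on the same complex domain.

On that domain the whole perturbation is $O(\varepsilon)$. Since $dH_1=0$ at $q=P_j$, the maps
$$\varphi\mapsto\big(\varphi,\ P_j,\ \omega,\ -\varepsilon A(P_j)\big),\qquad 1\le j\le m,\tag{5}$$
are $\omega$-tori of size $O(\varepsilon)$.

Now let $\omega\in\Omega_*$, and let $\iota$ be any $\omega$-torus of $C^r$-size at most $M$. We show that it is one of (5). All coordinates are regarded as functions of $\varphi$ through $\iota$. In Steps 1–3, constants are independent of $\varepsilon,F,\kappa,S,\delta,\omega$ and $\iota$.

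### Step 1. Localization

Put $Z=(q,p/\varepsilon)$. Then
$$DZ=\varepsilon\big(G(Z)+\mathcal R\big),\qquad \mathcal R=(\varepsilon^{-1}\partial_pH_1,\ -\varepsilon^{-2}\partial_qH_1)\circ\iota.\tag{6}$$
By Cauchy estimates and the vanishing of $\chi$ at the points $P_j$,
$$\|\mathcal R\|_{C^r}\le C\varepsilon,\qquad |\mathcal R|\le C\varepsilon|q-P_j|^{N+1}.$$

Condition (3) with $\lambda=0$ gives, for any function $g$,
$$\|g-\langle g\rangle\|_{C^l}\le C\|Dg\|_{C^{l+2d+1}}.\tag{7}$$
We have $\|Dp\|_{C^r}\le C\varepsilon$. Also $\langle p\rangle=O(\varepsilon)$, because $\langle Dq\rangle=0$. Hence $Z$ is bounded in $C^{r'}$.

By (6) and (7), the function $W=Z-\langle Z\rangle$ is uniformly $O(\varepsilon)$. Averaging (6) then gives $G(\langle Z\rangle)=O(\varepsilon)$. By compactness, the whole image of $Z$ lies within distance $\eta$ of a single zero of $G$, where $\eta=\eta(\varepsilon)\to0$ as $\varepsilon\to0$. We may assume $\eta\ge\varepsilon$.

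### Step 2. There is only one torus near $Z_j$

Suppose that this zero is $Z_j$. Let $e=\sup|Z-Z_j|\le\eta$ and $b=\sup|W|$. Averaging (6) and using (2),
$$|\langle Z\rangle-Z_j|^N\le C(b+e^{N+1}).$$
Since $e\le|\langle Z\rangle-Z_j|+b$ and $e$ is small, we get $e^N\le Cb$.

With $L=G'(Z_j)$, equation (6) gives
$$(D-\varepsilon L)W=\varepsilon(g-\langle g\rangle),\qquad g=G(Z)-G(\langle Z\rangle)-LW+\mathcal R.$$
Here $|g|\le C(eb+e^{N+1})\le Cb^{1+1/N}$. By (3), $\|(ik\cdot\omega-\varepsilon L)^{-1}\|\le C|k|^{2md}$. The Fourier coefficients of $W$ therefore satisfy both
$$|\widehat W_k|\le C\varepsilon|k|^{2md}b^{1+1/N}\qquad\text{and}\qquad|\widehat W_k|\le C|k|^{-r'}.$$
Taking the geometric mean with weights $\frac N{N+1}$ and $\frac1{N+1}$ gives
$$|\widehat W_k|\le C\varepsilon^{1/2}\,b\,|k|^{-d-1}.$$
Summing over $k$, we obtain $b\le C\varepsilon^{1/2}b$. Thus $b=0$, and so $e=0$.

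Now $Dy=0$ and $D\theta=y$. Hence $y=\omega$ and $u=0$, and $\iota$ is the torus (5).

### Step 3. Near the circle, the momentum $p_x$ vanishes

It remains to exclude the case where $|x|$, $|p|/\varepsilon$ and $|s-s_0|$ are at most $\eta$ on the whole torus, for some $s_0$.

Introduce coordinates $z\in\mathbb C$ and $w=(w_2,w_3)\in\mathbb C\times\mathbb R^{m-5}$ near $x=0$ by
$$x=\Big(\frac z{1+|z|^2},\ \frac{z^2}{1+|z|^2}+w_2,\ w_3\Big).$$
This change is tangent to the identity. Locally $\Sigma=\{w=0\}$, and $z$ is its affine coordinate. Let $(\xi,\psi)$ be the conjugate momenta, with pairing $\operatorname{Re}(\bar\xi\,dz)+\psi\cdot dw$. Put
$$Bw=(2iw_2,0),\qquad \Lambda w=(\mu w_2,(1+\mu)w_3).$$
Section 3 gives the following expansions, with analytic remainders:
$$|p_x|^2=|\xi|^2+|\psi|^2+O\big(|x|\,|(\xi,\psi)|^2\big),\qquad X=(iz,Bw)+O(|w|^3),$$
$$U=\tfrac12\nu^2\,w\cdot\Lambda w+O(|x||w|^2),\qquad \chi=1+O(|w|^2),$$
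$$-V_0+(\operatorname{Re}F)V_1+(\operatorname{Im}F)V_2=(-z+F,\,0)+O(|w|).$$

Let $Y=(\varepsilon w,\psi)$ and $R=|\xi|+|Y|$, so that $R=O(\varepsilon\eta)$. Using $\kappa,\delta\le\varepsilon^3$ and $|F|\le1$, Hamilton's equations become
$$\begin{aligned}
Dz&=(i\varepsilon\nu(s)-\kappa)z+\xi+\kappa F+O(\eta R),\\
D\xi&=(i\varepsilon\nu(s)+\kappa)\xi+O(R^2),\\
DY&=\varepsilon\begin{pmatrix}\nu_0B&\mathrm{Id}\\ \nu_0^2\Lambda&\nu_0B\end{pmatrix}Y+O(\varepsilon\eta R),\qquad \nu_0=\nu(s_0).
\end{aligned}\tag{8}$$
The constants in (8) depend only on the objects of Section 3.

The eigenvalues of the matrix in (8) are $\nu_0(\pm\sqrt\mu\pm2i)$ and, if $m>5$, $\pm\nu_0\sqrt{1+\mu}$. So the matrix is hyperbolic, uniformly in $s_0$. Along each orbit, the bounded function $Y$ is therefore the convolution of the error term with a kernel bounded by $Ce^{-\varepsilon|t|/C}$.

Let $\|\cdot\|_l$ denote the $L^l$ norm for the normalized measure on $\mathbb T^d$. Minkowski's inequality gives $\|Y\|_3\le C\eta\|R\|_3$. For small $\eta$ it follows that
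$$\|R\|_3\le2\|\xi\|_3.\tag{9}$$

We now average two identities. The first is $\frac12D|\xi|^2=\kappa|\xi|^2+O(R^3)$. With (9), it gives
$$\kappa\|\xi\|_2^2\le C_0\|\xi\|_3^3.\tag{10}$$
The constant $C_0\ge1$ depends only on the constants in (8), and in particular not on $c$.

For the second, the terms containing $i\varepsilon\nu\pm\kappa$ cancel in
$$D\operatorname{Re}(\bar\xi z)=|\xi|^2+\kappa\operatorname{Re}(\bar\xi F)+O(\eta R^2).$$
Moreover $|z|\le C\eta$, $|F|\le2c$, and $\big|D|\xi|\big|\le\kappa|\xi|+CR^2$ wherever $\xi\ne0$. Hence the $C^1$ function $|\xi|\operatorname{Re}(\bar\xi z)$ satisfies
$$D\big(|\xi|\operatorname{Re}(\bar\xi z)\big)\ge|\xi|^3-(2c+C\eta)\kappa|\xi|^2-C\eta R^3.$$
Average this inequality and use (9), (10) and $c=1/(4C_0)$. The result is
$$\|\xi\|_3^3\le\big(\tfrac12+C\eta\big)\|\xi\|_3^3 .$$
Thus $\xi\equiv0$. By (9), $w\equiv0$ and $p_x\equiv0$.

### Step 4. The system tunes itself to resonance

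Since $w=0$ and $p_x=0$, the remaining equations are exactly
$$Dy=0,\qquad D^2s=\delta\sin(s-S(y)),\qquad D\theta=y+\delta\sin(s-S(y))\nabla S(y),$$
$$Dz=(i\varepsilon\nu(s)-\kappa)z+\kappa F(\theta,y).$$
So $y$ is constant and $\langle\sin(s-S(y))\rangle=0$. Averaging the equation for $\theta$ then gives $y=\omega$.

In this step, constants may depend on all choices made before $\delta$. By (7), applied twice to $s$ and once to $u$, we have $s-\langle s\rangle=O(\delta)$ and $u=O(\delta)$. Hence $\sin(\langle s\rangle-S(\omega))=O(\delta)$. Since $\nu$ is $\pi$-periodic, $\nu(s)=\nu(S(\omega))+O(\delta)$. Therefore
$$Dz=\big(i\varepsilon\nu(S(\omega))-\kappa\big)z+\kappa F(\varphi,\omega)+O(\delta).$$

Let $k$ be such that $\omega\in\Omega_k$. The $k$-th Fourier coefficient of this equation reads
$$\big(\kappa+i[k\cdot\omega-\varepsilon\nu(S(\omega))]\big)\,\hat z_k=\kappa a_k(\omega)+O(\delta).$$
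By (4), the factor on the left has modulus at most $2\kappa$. For small $\delta$, the right side has modulus at least $\kappa c/4$. Thus
$$\sup|z|\ge|\hat z_k|\ge c/8 .$$
This contradicts the bound $|z|\le C\eta$ of Step 3, since $c$ is independent of $\varepsilon$.

So there is no torus near the circle. This proves the Proposition and Theorem A. ∎

## 5. Proof of Theorem B

The notation of Sections 3 and 4 is no longer in force.

### The Floquet matrix as an additional parameter

For a square matrix $A$, put $\mathcal L(A)=A\oplus\operatorname{ad}A$, where $(\operatorname{ad}A)Y=AY-YA$. Consider the condition
$$\|(ik\cdot\omega-\mathcal L(A))^{-1}\|\le\gamma^{-1}|k|^\tau\qquad(k\in\mathbb Z^d\setminus\{0\}).\tag{11}$$
The next lemma is a modifying-terms theorem in the sense of Moser [Mo]. We include a proof because $A$ may be singular and non-semisimple.

**Lemma 3.** *Let $\mathcal B\subset\mathbb T^m\times\mathbb R^n$ be compact. Let $g(\varphi,X,b,\varepsilon)\in\mathbb R^{2n}$, with $X\in\mathbb R^{2n}$, be analytic near $\mathbb T^d\times\{0\}\times\mathcal B\times\{0\}$, and suppose that $g=O(|X|^2)$ at $\varepsilon=0$. Let $\mathcal D$ be a compact set of real pairs $(\omega,A)$ satisfying (11).*

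*Then there are $\rho>0$ and a $C^\infty$ map $(\omega,A,b,\varepsilon)\mapsto(K,\lambda,M)$, defined for all $(\omega,A)$, for $b$ near $\mathcal B$ and for small $\varepsilon$, which vanishes at $\varepsilon=0$. Here $\lambda$ is a vector, $M$ is a matrix, and $K$ is a real analytic function of zero mean, bounded and holomorphic on $|\operatorname{Im}\varphi|<\rho$. Whenever $(\omega,A)\in\mathcal D$,*
$$DK=(A+M)K+g(\varphi,K,b,\varepsilon)+\lambda .$$

*Proof.* Introduce a further unknown matrix function $P(\varphi)$. We apply Newton's method to the errors
$$E=DK-(A+M)K-g(K)-\lambda,\qquad E'=DP-(A+M+g_X(K))P+PA .$$
Start from $(K,\lambda,M,P)=(0,0,0,\mathrm{Id})$, where both errors are $O(\varepsilon)$.

At step $j\ge0$ we work on the strip of width $\rho(1+2^{-j})$, with $\rho$ small and fixed. Let $\Pi_j$ be the Fourier truncation to $|k|\le N_j=N_04^j$. The parameters $(b,\varepsilon)$ range over a fixed complex neighbourhood, with $|\varepsilon|<\varepsilon_1$. The pair $(\omega,A)$ ranges over the complex neighbourhood $O_j$ of $\mathcal D$ of radius $r_j=c\gamma N_j^{-\tau-1}$. For small $c$, the bound (11) holds on $O_j$ for $0<|k|\le N_j$, with an extra factor $2$.

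Define the increment $(P\xi,\lambda',M',PY)$ by
$$\begin{aligned}
(D-A)\xi&=\Pi_j\big[P^{-1}(\lambda'+M'K-E)\big],&\langle P\xi\rangle&=0,\\
(D-\operatorname{ad}A)Y&=\Pi_j\big[P^{-1}\big((M'+g_{XX}(K)[P\xi])P-E'\big)\big],&\langle Y\rangle&=0.
\end{aligned}$$
The nonzero Fourier modes are solved using (11), first for $\xi$ and then for $Y$.

There remain the condition $\langle P\xi\rangle=0$ and the averages of the two equations. They form a finite linear system for $(\langle\xi\rangle,\lambda',M')$. When $K=0$ and $P=\mathrm{Id}$, its matrix is block triangular with identity diagonal blocks. When $K$ and $P-\mathrm{Id}$ are small on the strip of width $\rho$, the matrix is a small perturbation of this one, uniformly in $j$ and $N_0$. So the system is uniquely solvable with a uniform bound.

Let $e_j$ be the supremum of the errors at step $j$. The increment is holomorphic in the parameters and real for real arguments. It is bounded by $C^{j+1}e_j$ on an intermediate strip. The new errors consist of $E'\xi$, $E'Y$, terms quadratic in the increment, and truncation remainders. Hence
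$$e_{j+1}\le C^{j+1}e_j\big(e_j+\exp(-N_02^j/C)\big),$$
with $C$ independent of $j$ and $N_0$.

For $N_0$ large and $\varepsilon_1$ small, induction gives $e_j\le C\varepsilon_1\exp(-(3/2)^j)$. This also keeps $K$ and $P-\mathrm{Id}$ small. The iteration therefore converges to a solution on $\mathcal D$.

Finally, multiply the $j$-th increment by a cutoff in $(\omega,A)$ that equals $1$ on $\mathcal D$, is supported within distance $r_j/2$ of $\mathcal D$, and has $l$-th derivatives $O(r_j^{-l})$. By Cauchy estimates, the sum of these products converges in $C^\infty$. Every increment vanishes at $\varepsilon=0$, and every increment of $K$ has zero mean. ∎

### Reduction to a function on $\mathbb T^m$

Multiplicity is upper semicontinuous. So the set of $\omega$ for which all critical points of $\bar f_\omega$ have multiplicity at most $\mu$ is open. As $\mu\to\infty$, these sets exhaust almost all of $\Omega$.

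Fix $\mu$, $\gamma_0>0$ and a compact subset $\Omega_0$ of the $\mu$-th set such that $|\Omega\setminus\Omega_0|<\alpha/2$ and $|k\cdot\omega|\ge\gamma_0|k|^{-d}$ on $\Omega_0$ for all $k\ne0$. Put
$$n_1=2n+4n^2,\qquad L_0=\mu n_1,\qquad \tau=n_1L_0(d+2)+1,\qquad A_0(a)=\begin{pmatrix}0&h''(a)\\0&0\end{pmatrix}.$$
The $n_1\times n_1$ matrix $\mathcal L(A_0(a))$ is nilpotent. We can therefore fix $\gamma$ so that the pairs $(\omega,A_0(I(\omega)))$, $\omega\in\Omega_0$, satisfy (11) with $2\gamma$ in place of $\gamma$.

Let $\mathcal D$ be the set of pairs satisfying (11) with $\omega\in\Omega_0$ and $\|A-A_0(I(\omega))\|\le1$. Write $\vartheta=(\theta,q)$. Apply Lemma 3 with $b=(\beta,a)$, $\mathcal B=\mathbb T^m\times I(\Omega_0)$, $X=(X_1,X_2)\in\mathbb R^n\times\mathbb R^n$, and
$$g=\big(\nabla h(a+X_2)-\nabla h(a)-h''(a)X_2+\varepsilon\partial_If,\ \ -\varepsilon\partial_\vartheta f\big).$$
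The derivatives of $f$ are evaluated at $((\varphi,\beta)+X_1,\ a+X_2)$.

Write $\lambda=(\lambda_1,\lambda_2)$ and $K=(K_1,K_2)$. We eliminate the additional parameters by solving
$$A+M=A_0(a),\qquad \lambda_1=\nabla h(a)-(\omega,0).$$
At $\varepsilon=0$ we have $M=0$ and $\lambda=0$, so $a=I(\omega)$, $A=A_0(I(\omega))$ is a solution. Since $h''$ is invertible, the implicit function theorem gives smooth functions $a,A$ of $(\beta,\omega,\varepsilon)$ near $\mathbb T^m\times\Omega_0\times\{0\}$.

Set $\iota=(\vartheta,I)=((\varphi,\beta)+K_1,\ a+K_2)$. It is $O(\varepsilon)$-close to the unperturbed torus on the strip of width $\rho$. Call $(\beta,\omega,\varepsilon)$ *good* if $(\omega,A(\beta,\omega,\varepsilon))\in\mathcal D$. At a good point, with $H=h+\varepsilon f$,
$$D\vartheta=\partial_IH\circ\iota,\qquad DI=-\partial_\vartheta H\circ\iota+\lambda_2.$$

Consider the averaged action
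$$\Phi(\beta,\omega,\varepsilon)=\langle I\cdot D\vartheta-H\circ\iota\rangle .$$
At a good point, its first variation with respect to $\iota$ is $-\lambda_2\cdot\langle\delta\vartheta\rangle$. Translations of $\varphi$ leave the action invariant, so the first $d$ components of $\lambda_2$ vanish. Since $\langle K_1\rangle=0$ for all parameter values, the last $m$ components equal $-\partial_\beta\Phi$. Thus **every good critical point of $\Phi(\cdot,\omega,\varepsilon)$ gives an $\omega$-torus**, and different $\beta$ give different tori.

At $\varepsilon=0$, the action is independent of $\beta$ and its first variation vanishes. Hence
$$\Theta=(\Phi-\Phi|_{\varepsilon=0})/\varepsilon$$
is smooth, and $\Theta(\beta,\omega,0)=-\bar f_\omega(\beta)$. By the Lusternik–Schnirelmann theorem, $\Theta(\cdot,\omega,\varepsilon)$ has at least $m+1$ critical points on $\mathbb T^m$. It remains to show that for most $\omega$ all of them are good.

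### All critical points are good for most frequencies

The critical points need not depend smoothly on $\omega$. We bypass this by constructing a polynomial with smooth coefficients whose roots include their Floquet exponents.

Let $\omega_0\in\Omega_0$, and let $\beta_0$ be a critical point of $\bar f_{\omega_0}$, of multiplicity $l\le\mu$. Let $e_1=1,e_2,\dots,e_l$ be functions of $\beta$ forming a basis of its local algebra. Consider the ring of smooth germs at $(\beta_0,\omega_0,0)$ modulo the ideal $(\partial_\beta\Theta)$. By the Malgrange preparation theorem [Mal], the $e_i$ generate this ring as a module over the smooth germs in $(\omega,\varepsilon)$.

Thus the entries of $\mathcal L=\mathcal L(A(\beta,\omega,\varepsilon))$ satisfy
$$\mathcal L_{ab}\,e_i\equiv\sum_jC_{ai,bj}(\omega,\varepsilon)\,e_j\pmod{\partial_\beta\Theta},$$
where $C$ is a smooth square matrix of size $L=ln_1\le L_0$.

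At a nearby critical point of $\Theta$ these congruences are equalities. If $\mathcal L\xi=t\xi$ there, with $\xi\neq0$, then the nonzero vector $(\xi_be_j)$ is an eigenvector of $C$ with eigenvalue $t$. So every eigenvalue of $\mathcal L$ at every nearby critical point is a root of
$$Q(t;\omega,\varepsilon)=\det(t-C(\omega,\varepsilon)).$$

By compactness, finitely many such monic polynomials account for all critical points with $\omega\in\Omega_0$ and $\varepsilon$ small. Each is defined for $\omega$ in a ball, on which its coefficients have bounded derivatives.

The $L$-th derivative of $\omega\mapsto i^{-L}Q(ik\cdot\omega;\omega,\varepsilon)$ in the direction $k/|k|$ equals
$$L!\,|k|^L+O(|k|^{L-1}).$$
Its real part is at least $1$ for large $|k|$. We use the standard sublevel estimate: if a real function on an interval satisfies $|\phi^{(L)}|\ge1$, then $\{|\phi|<\sigma\}$ has measure at most $C_L\sigma^{1/L}$. With Fubini's theorem it gives
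$$\big|\{\omega:\ |Q(ik\cdot\omega;\omega,\varepsilon)|<|k|^{-L_0(d+1)}\}\big|\le C|k|^{-d-1},$$
uniformly for small $\varepsilon$.

Discard these sets for all $|k|\ge k_1$ and all the polynomials $Q$. If $k_1$ is large, their total measure is less than $\alpha/2$.

For each remaining $\omega\in\Omega_0$ and each $|k|\ge k_1$, the distance from $ik\cdot\omega$ to any root of $Q$ is at least $C^{-1}|k|^{-L_0(d+2)}$. So at every critical point,
$$\|(ik\cdot\omega-\mathcal L)^{-1}\|\le C|k|^{n_1L_0(d+2)}=C|k|^{\tau-1}.$$
After increasing $k_1$, independently of $\varepsilon$, this implies (11) for $|k|\ge k_1$. The finitely many conditions with $|k|<k_1$ hold for all $\beta$ and all $\omega\in\Omega_0$ when $\varepsilon$ is small, by the choice of $\gamma$ and continuity.

Thus, for $\omega$ outside a set of measure less than $\alpha$, all critical points are good. They give at least $m+1$ $\omega$-tori. ∎

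## References

[BK] D. Bernstein, A. Katok, Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians, *Invent. Math.* 88 (1987).

[Ca] H. Cartan, Variétés analytiques réelles et variétés analytiques complexes, *Bull. Soc. Math. France* 85 (1957).

[C1] C.-Q. Cheng, Birkhoff–Kolmogorov–Arnold–Moser tori in convex Hamiltonian systems, *Comm. Math. Phys.* 177 (1996).

[C2] C.-Q. Cheng, Lower dimensional invariant tori in the regions of instability for nearly integrable Hamiltonian systems, *Comm. Math. Phys.* 203 (1999).

[CW] C.-Q. Cheng, S. Wang, The surviving of lower dimensional tori from a resonant torus of Hamiltonian systems, *J. Differential Equations* 155 (1999).

[CKLY] F. Cong, T. Küpper, Y. Li, J. You, KAM-type theorem on resonant surfaces for nearly integrable Hamiltonian systems, *J. Nonlinear Sci.* 10 (2000).

[CG] L. Corsi, G. Gentile, Resonant tori of arbitrary codimension for quasi-periodically forced systems, arXiv:1403.2872.

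[KP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[LY] Y. Li, Y. Yi, A quasi-periodic Poincaré's theorem, *Math. Ann.* 326 (2003).

[Mal] B. Malgrange, *Ideals of Differentiable Functions*, Oxford University Press, 1966.

[Mañ] R. Mañé, On the minimizing measures of Lagrangian dynamical systems, *Nonlinearity* 5 (1992).

[Mi] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton University Press, 1965.

[Mo] J. Moser, Convergent series expansions for quasi-periodic motions, *Math. Ann.* 169 (1967).

[PK] P. Plotnikov, I. Kuznetsov, Kolmogorov's theorem for low-dimensional invariant tori of Hamiltonian systems, arXiv:1506.00383.

[QLY] W. Qian, Y. Li, X. Yang, Quasiperiodic Poincaré persistence at high degeneracy, arXiv:2111.11619.

[S] M. B. Sevryuk, Whitney smooth families of invariant tori within the reversible context 2 of KAM theory, *Regul. Chaotic Dyn.* 21 (2016).

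[Ta] F. Takens, The minimal number of critical points of a function on a compact manifold and the Lusternik–Schnirelman category, *Invent. Math.* 6 (1968).

[Tre] D. V. Treshchev, The mechanism of destruction of resonance tori of Hamiltonian systems, *Math. USSR-Sb.* 68 (1991).

[Tru] F. Trujillo, Surviving lower dimensional invariant tori of a resonant torus with any number of resonances, arXiv:2109.10064.
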